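\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bits}{\{\pm 1\}}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Fourier growth of protocols at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Fourier growth of two-party communication protocols, up to logarithmic factors. If a protocol sends $c$ bits, then the absolute values of the level-$k$ Fourier coefficients of its XOR-fiber sum to at most $(c \cdot \polylog n)^{k/2}$. Girish, Sinha, Tal and Wu proved this for $k=1$ and left it open for $k \geq 2$. The bound comes from an exact simulation of protocols with weakly correlated inputs by decision trees. As an application, the vector-in-subspace problem requires $\Omega(\sqrt{n}/\log^3 n)$ bits of communication, which nearly matches Raz's protocol.
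\end{abstract}

\maketitle

\section{Introduction}

A Fourier growth bound limits the weight that a function can place on each level of its spectrum. For $f:\bits^n \to \R$, the quantity of interest is
$$L_k(f) = \sum_{S \subseteq [n] : |S|=k} |\widehat f(S)| .$$
Such bounds lead to learning algorithms~\cite{Man}, pseudorandom generators~\cite{CHHL}, and separations between quantum and classical computation~\cite{RT,BS,SSW}.

Decision trees are the basic example. A tree of depth $d$ has $L_k \leq \binom{d}{k}$, as can be seen by treating each leaf separately. Cancellations between the leaves bring this down to roughly its square root. O'Donnell and Servedio~\cite{OS} showed this for $k=1$, and Tal~\cite{Tal} for larger $k$. The sharp form is the following.

\begin{theorem*}[Sherstov, Storozhenko and Wu~\cite{SSW}]
If $f:\bits^n \to \{0,1\}$ is computed by a decision tree of depth $d$, then for every $k \in [n]$,
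$$L_k(f) \leq C^k \sqrt{\tbinom{d}{k} (1+\ln n)^{k-1}} .$$
\end{theorem*}

Here and below $C$ denotes an absolute constant, which may change from line to line. We assume $n \geq 2$, and $\log$ is in base two.

Does the same cancellation occur in communication protocols? Suppose that Alice holds $x \in \bits^n$, Bob holds $y \in \bits^n$, and they run a randomized protocol that sends at most $c$ bits. The transcript and the public coins determine whether they accept. The {\em XOR-fiber} of the protocol is the function
$$h(z) = \Pr[\text{the protocol accepts } (X, X \cdot z)] ,$$
where $X \in \bits^n$ is uniform and the product is coordinate-wise. Treating each rectangle of the protocol separately gives $L_k(h) \leq O(c)^k$; see~\cite{GRT,GSTW}. Better bounds are known for the first two levels.

\begin{theorem*}[Girish, Sinha, Tal and Wu~\cite{GSTW}]
The XOR-fiber $h$ of a $c$-bit protocol satisfies
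$$L_1(h) \leq C \sqrt{c} \qquad \& \qquad L_2(h) \leq C c^{3/2} \log^3 n .$$
\end{theorem*}

To our knowledge, these are the best previous bounds. That work left open whether the exponent $3/2$ can be lowered to $1$, and more generally whether $L_k(h)$ grows like $c^{k/2}$, as it does for trees. We answer both questions.

\begin{theorem}\label{thm:main}
The XOR-fiber $h$ of a $c$-bit protocol satisfies, for every $k \in [n]$,
$$L_k(h) \leq C^k (\log n)^{k-1/2} \Big( \frac{c}{k} + \log^2 n \Big)^{k/2} .$$
\end{theorem}

For $k < c \leq n$, the bound cannot be improved by more than a factor of $(\log n)^{O(k)}$. Take $k$ disjoint blocks of coordinates, each of odd size $\Theta(c/k)$. Alice sends these coordinates of $x$, and Bob announces the product of the majorities of $x \cdot y$ on the blocks. The fiber has $L_k(h) \geq \Omega(c/k)^{k/2}$.

Theorem~\ref{thm:main} follows from a structural statement: when the inputs are weakly correlated, every protocol is a decision tree. For $z \in \bits^n$ and $0 < \rho \leq 1$, let $\mu_{\rho z}$ be the following distribution of $(X,Y)$. The pairs $(X_j,Y_j)$ are independent, each of $X_j$ and $Y_j$ is a uniform sign, and $\E[X_j Y_j] = \rho z_j$.

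\begin{theorem}\label{thm:sim}
There is a constant $C$ so that the following holds. For every $c$-bit protocol and every $0 < \rho \leq \frac{1}{C \log n}$, there is a randomized decision tree such that on every input $z \in \bits^n$:
\begin{enumerate}
\item The output of the tree is distributed exactly as the transcript of the protocol on inputs drawn from $\mu_{\rho z}$.
\item For every $t \geq 1$, the probability that the tree makes more than $C(\frac{c}{\log n} + t)$ queries is at most $2^{-t}$.
\end{enumerate}
\end{theorem}

At the largest allowed $\rho$, the number of queries has the right order. If the players exchange their first $c/2$ coordinates, then flipping any one of these coordinates of $z$ moves the transcript by $\rho$ in statistical distance. An exact simulation must then make $\rho c/2$ queries on average.

\subsubsection*{The proof.}
The argument in~\cite{GSTW} moves to Gaussian space, and adds messages that keep the two sides of the current rectangle well spread. It was also pointed out there that lifting theorems for small gadgets would give strong Fourier growth bounds. The randomized lifting theorems of~\cite{GPW,CFKMP} do not suffice for this purpose. Their gadgets have size polynomial in $n$, and this size is lost at every level. Their proofs, too, repeatedly pass to well-spread subsets.

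We never look for a well-spread subset. Instead, we follow the method that Rao and Yehudayoff~\cite{RY} used to prove anti-concentration for inner products. Three ingredients are taken from their work. The first is to expose the entropy of the inputs one coordinate at a time, and to track the conditional biases. The second is to carry the power $1+\nu$ through the induction, with $\nu$ about $1/\log n$. Strict convexity then yields a gain at every coordinate whose two branches differ. The third is to count exceptional outcomes by encoding them explicitly.

In~\cite{RY} the induction bounds a Fourier coefficient. Here it must produce an algorithm. The new ingredient is an online procedure that removes one coordinate from a protocol. The players imitate the missing coordinate privately, and only occasionally interrupt the conversation to query $z$. Strict convexity pays for these interruptions. The procedure represents a weak bit by a random walk, an idea that appears in the work of Ben-David and Blais on noisy queries~\cite{BB}.

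\begin{remark*}
We do not determine the correct powers of $\log n$. We also do not know whether Theorem~\ref{thm:sim} holds for constant $\rho$ with $O(c+t)$ queries.
\end{remark*}

\subsection*{Applications}

\subsubsection*{Quantum Communication}
In the {\em vector-in-subspace} problem~\cite{Kre,Raz}, the dimension $n$ is even, Alice holds a unit vector $v \in \R^n$, and Bob holds a subspace $H$ of dimension $n/2$. They are promised that $v \in H$ or $v \in H^\perp$, and must decide which. One quantum message of $\lceil \log n \rceil$ qubits solves the problem.

Raz~\cite{Raz} gave a classical protocol with $O(\sqrt n)$ bits. Klartag and Regev~\cite{KR} proved that $\Omega(n^{1/3})$ bits are necessary, and left the gap open. Grupel~\cite{Gru} closed it for a restricted class of protocols. We close it for all protocols, up to logarithmic factors.

\begin{theorem}\label{thm:vsp}
Every randomized protocol that solves the vector-in-subspace problem with error at most $\frac13$ sends $\Omega(\sqrt{n}/\log^3 n)$ bits.
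\end{theorem}

\subsubsection*{Lifting}
Let $f$ be a partial Boolean function on $\bits^n$, and let $\rho$ be as in Theorem~\ref{thm:sim}. Suppose that for every $z$ in the domain of $f$, a $c$-bit protocol outputs $f(z)$ with probability at least $\frac23$ on inputs from $\mu_{\rho z}$. Then $f$ has randomized query complexity $O(1+c/\log n)$. So a gadget of one bit per player suffices for lifting, provided that the protocol tolerates this noise.

\subsubsection*{Parity Decision Trees}
A function computed by a parity decision tree of depth $d$ is the XOR-fiber of a $2d$-bit protocol. Girish, Tal and Wu~\cite{GTW} proved $L_k \leq d^{k/2} \cdot O(k \log n)^k$ for such functions. When $d \geq k \log^2 n$, Theorem~\ref{thm:main} improves this to $(d/k)^{k/2} \cdot O(\log n)^k$.

\section{Harmonic Analysis}

Noise multiplies each level of the spectrum by a known factor. If $(X,Y) \sim \mu_{\rho z}$, then $X$ is uniform and independent of $X \cdot Y$. The coordinates of $X \cdot Y$ are independent, with means $\rho z_j$. Therefore,
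\begin{align}
\Pr_{\mu_{\rho z}}[\text{the protocol accepts}] = \sum_{S} \rho^{|S|} \, \widehat h(S) \prod_{j \in S} z_j . \tag{$\star$}
\end{align}
Theorem~\ref{thm:sim} says that a decision tree computes the left hand side. The right hand side shows that returning to $h$ costs $\rho^{-k}$ at level $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the largest $\rho$ allowed by Theorem~\ref{thm:sim}. Make the tree reject when it is about to exceed
$$d = \big\lceil C \big(\tfrac{c}{\log n} + k \log n \big) \big\rceil$$
queries. Let $f(z)$ be its acceptance probability. It differs from $(\star)$ by at most $n^{-k}$ at every point, and hence in every Fourier coefficient. It is also a convex combination of deterministic trees of depth $d$. By the theorem of Sherstov, Storozhenko and Wu,
$$\rho^k L_k(h) \leq 1 + L_k(f) \leq 1 + \frac{C^k}{\sqrt{\log n}} \Big( \frac{e d \log n}{k} \Big)^{k/2} .$$
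Since $\frac{d \log n}{k} \leq C(\frac{c}{k} + \log^2 n)$ and $\rho^{-1} \leq C \log n$, the theorem follows.
\end{proof}

\section{The Hypercube}

This section proves Theorem~\ref{thm:sim}. We pass from a protocol to a tree through a model that contains both.

A {\em query protocol on $j$ coordinates} is a private-coin protocol with inputs $x,y \in \bits^j$, in which the players may also query coordinates of $z \in \bits^n$. The answers become part of the transcript. The transcript so far determines who speaks next, or which coordinate is queried. The length need not be bounded, but the protocol must halt almost surely for all $x,y,z$. A query protocol on zero coordinates is a randomized decision tree.

By the usual rectangle property, the probability of reaching a partial transcript $s$ has the form
$$F_s(x,y,z) = A_s(x) B_s(y) Z_s(z) .$$
Here $A_s$ is the product of the conditional probabilities of Alice's symbols, $B_s$ is the same for Bob, and $Z_s \in \{0,1\}$ indicates that the answers agree with $z$. Complete transcripts are called {\em leaves}.

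Fix the parameters
$$W = \frac{32}{31}, \qquad \nu = \frac{\log W}{48 \log n}, \qquad 0 < \rho \leq \frac{\nu}{128} .$$
Let $\eta = 2^{-\lceil \log n \rceil}$, and define the grid
$$G = \{0, \pm \eta, \pm 2\eta, \pm 4 \eta, \ldots, \pm \tfrac12, \pm 1\} .$$

A {\em call for coordinate $j$} consists of four symbols. One player sends a pair $(j,a)$ with $a \in G$. The other sends an element of $G$. The coordinate $z_j$ is queried. Finally, the first player sends an element of $G \times \{3,4\}$. Symbols of these four kinds are regarded as distinct from each other, and from the bits of the original protocol. Denote by $r(\ell)$ the number of calls in a leaf $\ell$.

\subsection{A Single Coordinate}

The next lemma removes the last coordinate of the inputs.

\begin{lemma}\label{lem:one}
Let $\Pi$ be a query protocol on $j \geq 1$ coordinates that makes no calls for coordinate $j$. There are query protocols $\Pi^1,\Pi^2$ on $j-1$ coordinates, whose leaves are leaves of $\Pi$ with calls for coordinate $j$ inserted, so that the following holds. For all $u,v \in \bits^{j-1}$, all $z \in \bits^n$, and every leaf $\ell$ of $\Pi$,
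\begin{align}
\E_{\omega} \sum_{\ell'} F_{\ell'}(u,v,z) & = \E F_\ell(uX_j,vY_j,z) , \label{eq:exact} \\
\E_{\omega} \sum_{\ell'} W^{r(\ell')-r(\ell)} F_{\ell'}(u,v,z)^{1+\nu} & \leq (1+\tfrac1n) \E \big[ F_\ell(uX_j,vY_j,z)^{1+\nu} \big] . \label{eq:pot}
\end{align}
Here $\omega \in \{1,2\}$ is uniform, $\ell'$ ranges over the leaves of $\Pi^\omega$ obtained from $\ell$, and $(X_j,Y_j)$ is distributed as in $\mu_{\rho z}$.
\end{lemma}

We use two claims, which are proved in the appendices. The first measures the gain from strict convexity.

\begin{claim}\label{clm:convex}
Let $X,Y$ be uniform signs with $|\E[XY]| \leq \rho$. For all $\alpha,\beta \in [-1,1]$,
$$\E \big[ (1+\alpha X)^{1+\nu} (1+\beta Y)^{1+\nu} \big] \geq 1 + 24 \rho (\alpha^2+\beta^2) .$$
\end{claim}

The second concerns a walk on $G$. A {\em step} from $a \neq \pm 1$ moves to one of the two neighbors $a'$ of $a$ in $G$. Its probabilities $P(a,a')$ are chosen so that the mean of $a'$ is $a$. No steps are taken from $\pm 1$.

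For $\alpha \in [-1,1]$, let $\rd(\alpha)$ be the distribution with mean $\alpha$ that is supported on one point of $G$, or on two consecutive points. Note that
\begin{align}
\E_{a \sim \rd(\alpha)} a^2 \leq 4 \alpha^2 + \eta^2 . \label{eq:round}
\end{align}

\begin{claim}\label{clm:stop}
Let $\alpha = \sum_i p_i \alpha_i$ be a convex combination of points in $[-1,1]$. There is a randomized stopping rule under which the walk started from $\rd(\alpha)$ stops almost surely, and its final position has distribution $\sum_i p_i \rd(\alpha_i)$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
For each partial transcript $s$ of $\Pi$, write
$$A_s(u x_j) = \bar A_s (1+\alpha_s x_j) \qquad \& \qquad B_s(v y_j) = \bar B_s (1+\beta_s y_j) ,$$
with $\alpha_s,\beta_s \in [-1,1]$. Alice can compute $\bar A_s,\alpha_s$ from $u$, and Bob can compute $\bar B_s,\beta_s$ from $v$. Set $\bar F_s = \bar A_s \bar B_s Z_s(z)$. Then
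\begin{align}
\E F_s(uX_j,vY_j,z) = \bar F_s \, (1+\rho z_j \alpha_s \beta_s) . \label{eq:target}
\end{align}
We first realize the factor $\bar F_s$, and then the correction.

\medskip
{\em The free process.}
Alice keeps a private position $a \in G$, and Bob keeps a private position $b \in G$. Both start at $0$.

Suppose that Alice speaks at $s$, and let $s_1,s_2,\ldots$ be the extensions of $s$ by one symbol. With $p_i = \bar A_{s_i}/\bar A_s$, we have $\sum_i p_i = 1$ and $\sum_i p_i \alpha_{s_i} = \alpha_s$. Alice walks from her current position, using the rule of Claim~\ref{clm:stop}. If she stops at $a$, she chooses $s_i$ with probability proportional to $p_i \cdot \rd(\alpha_{s_i})(a)$. Bob acts in the same way. The queries of $\Pi$ are made as before.

By induction on $s$, this process arrives at $s$ with positions $a,b$ with probability
\begin{align}
\bar F_s \cdot \rd(\alpha_s)(a) \cdot \rd(\beta_s)(b) . \label{eq:free}
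\end{align}
It halts almost surely, because $\Pi$ does. A {\em history} $H$ is a finite record of the free process, including its private steps and stopping decisions. Denote its probability by $\Pr_0[H]$. Comparing \eqref{eq:target} with \eqref{eq:free}, we need to multiply this probability by $1+\rho z_j ab$.

\medskip
{\em Four modes.}
Let $\chi(a,b)$ be $1$, $\frac12$ or $0$ according to whether $|a|$ is larger than, equal to, or smaller than $|b|$. Split $1+\rho z_j ab$ into the four weights
\begin{align*}
w_1(a,b) & = \tfrac12 - 2\rho a^2 , & w_3(a,b) & = 2\rho a^2 + \rho z_j ab \, \chi(a,b) , \\
w_2(a,b) & = \tfrac12 - 2\rho b^2 , & w_4(a,b) & = 2\rho b^2 + \rho z_j ab \, \chi(b,a) .
\end{align*}
They are non-negative, and
\begin{align}
w_3(a,b) \leq 3 \rho a^2 \qquad \& \qquad w_4(a,b) \leq 3 \rho b^2 . \label{eq:small}
\end{align}

The new protocol has a public {\em mode} $m \in \{1,2,3,4\}$, which starts at $\omega$. The mode is $1$ or $2$ until the first call for $j$, and is $3$ or $4$ from then on. In mode $3$ the values $a$ and $z_j$ are public. In mode $4$ the values $b$ and $z_j$ are public. We maintain the following identity, in which the probability includes the choice of $\omega$. For every history $H$ that ends with positions $a,b$,
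\begin{align}
\Pr[H \text{ occurs and ends in mode } m] = \Pr\nolimits_0[H] \cdot w_m(a,b) . \label{eq:inv}
\end{align}
It holds for the empty history. All actions other than steps of the walks are performed exactly as in the free process, so they preserve it.

It remains to describe a step. Suppose that Alice is about to step from $a$. Bob's steps are symmetric, with modes $1,3$ exchanged with modes $2,4$. Let $a' \sim P(a,\cdot)$, and write
$$\sigma^2 = \E (a'-a)^2, \qquad w_m = w_m(a,b), \qquad \bar w_m = \E w_m(a',b) .$$
The step is {\em small} if both neighbors of $a$ have absolute value less than $|b|$. Let $M = \{3\}$ if the step is small, and $M = \{3,4\}$ otherwise.

We have $\bar w_1 = w_1 - 2\rho\sigma^2$ and $\bar w_2 = w_2$. For a small step, $\chi(b,\cdot)$ equals one at $a$ and at both neighbors, so $\bar w_4 = w_4$. The sum of all four weights is affine in $a$. In both cases, therefore,
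\begin{align}
\sum_{m \in M} \bar w_m = 2\rho\sigma^2 + \sum_{m \in M} w_m . \label{eq:pool}
\end{align}

Alice makes a call if the mode is in $M$. She can test this, since $b$ is public in mode $4$. In mode $1$, she makes a call with probability $2\rho\sigma^2/w_1$. She makes no other calls.
\begin{itemize}
\item[--] If there is no call, the mode $m$ is unchanged. Alice privately moves to $a'$ with probability $P(a,a') w_m(a',b)/\bar w_m$. In modes $1$ and $2$, this does not depend on $b$ or $z_j$. In mode $4$, she knows both.
\item[--] If there is a call, Alice sends $(j,a)$, Bob sends $b$, and $z_j$ is queried. Alice then chooses and sends a new position $a'$ and a new mode $m' \in M$, with probability
$$\frac{P(a,a') \, w_{m'}(a',b)}{\sum_{m \in M} \bar w_m} .$$
\end{itemize}
Both positions are public right after a call. Every step of Alice in mode $3$ is a call, and so is every step of Bob in mode $4$. So the required values are indeed public.

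To verify \eqref{eq:inv}, measure probabilities in units of $\Pr_0[H]$. For $m \notin M$, the mass that is in mode $m$ and makes no call is $\bar w_m$. By \eqref{eq:pool}, the mass that makes a call is $\sum_{m \in M} \bar w_m$. For every $m$, the mass that arrives at $a'$ in mode $m$ is thus $P(a,a') w_m(a',b)$, as required.

By \eqref{eq:inv}, each history is at most twice as likely as in the free process. So the new protocols halt almost surely. Sum \eqref{eq:inv} over the modes and over the histories that end at $\ell$. Together with \eqref{eq:free} and \eqref{eq:target}, this gives \eqref{eq:exact}.

\medskip
{\em Counting the calls.}
Let $N$ be the number of calls for coordinate $j$ made so far. We claim that for $m \in \{3,4\}$,
\begin{align}
\E \big[ W^N \mathbf{1}\{H \text{ occurs and ends in mode } m\} \big] \leq 2 \Pr\nolimits_0[H] \cdot w_m(a,b) . \label{eq:calls}
\end{align}
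The proof is by induction on $H$. Actions without a call multiply both sides by the same factor, so consider a call by Alice.

We have $\sigma^2 = a^2/2$ when $|a| > \eta$, and $\sigma^2 = \eta^2$ otherwise. Hence $a^2 \leq 2\sigma^2$, and each neighbor $a'$ satisfies $(a')^2 \leq 8 \sigma^2$. If the step is not small, then $b^2 \leq 8\sigma^2$ as well. By \eqref{eq:small},
$$\sum_{m \in M} w_m \leq 30 \rho \sigma^2 .$$
In words, at least one sixteenth of the calling mass makes its first call. By induction and \eqref{eq:pool}, the average of $W^N$ over the calling mass, after the call, is at most
$$W \cdot \frac{2\rho\sigma^2 + 2\sum_{m \in M} w_m}{2\rho\sigma^2 + \sum_{m \in M} w_m} \leq W \cdot \frac{31}{16} = 2 .$$
Given $H$, the choice of $(a',m')$ does not depend on $N$. This proves \eqref{eq:calls}.

\medskip
{\em Paying for the calls.}
Sum over the histories that end at $\ell$. Modes $1$ and $2$ have $N=0$, and contribute at most $\bar F_\ell$ together. For modes $3$ and $4$, use \eqref{eq:calls}, \eqref{eq:small}, \eqref{eq:free} and \eqref{eq:round}. We get
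\begin{align*}
\E_\omega \sum_{\ell'} W^{r(\ell')-r(\ell)} F_{\ell'}
& \leq \bar F_\ell \big( 1 + 24 \rho (\alpha_\ell^2+\beta_\ell^2) + 12 \rho \eta^2 \big) \\
& \leq (1+\tfrac1n) \, \bar F_\ell \big( 1 + 24 \rho (\alpha_\ell^2+\beta_\ell^2) \big) .
\end{align*}

Next, $F_{\ell'} \leq \bar F_\ell$ for every $\ell'$. Indeed, conditioning on $\omega$ at most doubles probabilities. The leaf with no new calls has probability at most $\bar F_\ell$, because $w_1,w_2 \leq \frac12$. Every other leaf has probability at most $12 \rho \bar F_\ell$, because $w_3+w_4 \leq 6\rho$.

It follows that the left hand side of \eqref{eq:pot} is at most
$$(1+\tfrac1n) \, \bar F_\ell^{1+\nu} \big( 1 + 24 \rho (\alpha_\ell^2+\beta_\ell^2) \big) .$$
Since $F_\ell(uX_j,vY_j,z) = \bar F_\ell (1+\alpha_\ell X_j)(1+\beta_\ell Y_j)$, Claim~\ref{clm:convex} completes the proof.
\end{proof}

\subsection{A Few Short Transcripts}

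Start with a $c$-bit private-coin protocol $\Pi_n$. Choose $\omega_1,\ldots,\omega_n \in \{1,2\}$ uniformly and independently. For $j=n,\ldots,1$, apply Lemma~\ref{lem:one} to $\Pi_j$ and set $\Pi_{j-1} = \Pi_j^{\omega_j}$.

The calls for one coordinate reveal information about the remaining ones, and so they may trigger further calls. The next lemma limits how much a call can reveal.

\begin{lemma}\label{lem:enc}
For every choice of $\omega_1,\ldots,\omega_n$, the number of leaves of $\Pi_0$ with exactly $r$ calls is at most $4^{c+1} n^{24 r}$.
\end{lemma}

\begin{proof}
The symbols used in calls belong to an alphabet $\Sigma$ of size $(n+3)|G|+2$. Since $|G| = 2 \lceil \log n \rceil+3$, we have $2|\Sigma| \leq n^6$. A leaf with $r$ calls is determined by the following data:
\begin{itemize}
\item[--] The original transcript, which has some length $c' \leq c$.
\item[--] The set of $4r$ places, among $c'+4r$, that hold symbols of calls.
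\item[--] The $4r$ symbols in these places.
\end{itemize}
The number of choices is at most
\begin{equation*}
\sum_{c' \leq c} 2^{c'} \cdot 2^{c'+4r} \cdot |\Sigma|^{4r} \leq 4^{c+1} n^{24 r} . \qedhere
\end{equation*}
\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
The tree can sample the public coins of the protocol, so assume that they are fixed. The tree samples $\omega_1,\ldots,\omega_n$, runs $\Pi_0$, and outputs the transcript with all calls erased. Applying \eqref{eq:exact} once for each coordinate shows that the output has the right distribution.

Each call makes one query, so it remains to bound the number of calls. Fix $z$, and define
$$\Phi_j = \E \sum_{\ell \text{ a leaf of } \Pi_j} W^{r(\ell)} F_\ell(X_{\leq j},Y_{\leq j},z)^{1+\nu} .$$
The expectation is over the $\omega$'s and over $(X,Y) \sim \mu_{\rho z}$. We have $\Phi_n \leq 1$. By \eqref{eq:pot}, we have $\Phi_{j-1} \leq (1+\frac1n)\Phi_j$. Hence $\Phi_0 \leq e$.

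Let $p_r$ be the probability that exactly $r$ calls are made. Any $K$ non-negative numbers satisfy $(\sum_i F_i)^{1+\nu} \leq K^\nu \sum_i F_i^{1+\nu}$. By Lemma~\ref{lem:enc} and Jensen's inequality,
$$p_r^2 \leq p_r^{1+\nu} \leq \big(4^{c+1} n^{24 r}\big)^{\nu} \, W^{-r} \, \Phi_0 \leq e \cdot 4^{\nu(c+1)} \, W^{-r/2} .$$
The last step uses $n^{24\nu} = W^{1/2}$. So,
$$p_r \leq 2^{1+\nu(c+1)} \, W^{-r/4} .$$
Since $\nu \leq 1/\log n$, the sum of $p_r$ over $r > C(\frac{c}{\log n}+t)$ is at most $2^{-t}$ for a large enough constant $C$.
\end{proof}

\section{The Sphere}

We now deduce Theorem~\ref{thm:vsp} from the case $k=2$ of Theorem~\ref{thm:main}. As in~\cite{KR}, protocols on continuous inputs are assumed to be measurable. We may assume that $n$ is large.

Fix a $c$-bit protocol that accepts when $v \in H$ and rejects when $v \in H^\perp$, with error at most $\frac13$. Let the players first apply a common uniformly random orthogonal map to their inputs. Write $P_H$ for the orthogonal projection onto $H$. The acceptance probability on any pair $(v,H)$ now has the form $p(\|P_H v\|^2)$, where
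$$p(1) - p(0) \geq \tfrac13 .$$

The protocol also runs in every dimension $d \leq n/2$. Given a unit vector $v \in \R^d$ and a subspace $E \subseteq \R^d$, Bob pads $E$ to dimension $n/2$ with coordinate vectors outside $\R^d$. The acceptance probability is $p(\|P_E v\|^2)$.

For $0<k<d$, let $T_{d,k} = \|P_E v\|^2$, where $v$ is a uniform unit vector in $\R^d$ and $E$ is an independent uniform subspace of dimension $k$. This is a beta variable. Its density is proportional to $t^{k/2-1}(1-t)^{(d-k)/2-1}$, and for every positive integer $q$,
\begin{align}
\E T_{d,k}^q = \prod_{i=0}^{q-1} \frac{k+2i}{d+2i} \leq \Big( \frac{k+2q}{d} \Big)^q . \label{eq:beta}
\end{align}

Let $m$ be the largest even integer with $m+2 \leq n/2$. For $1 \leq k \leq m+1$, define
$$g_k = \E p(T_{m+2,k}) .$$
We pass from $p(0)$ to $p(1)$ through $g_1,g_3,\ldots,g_{m+1}$.

\subsection{A Single Increment}

\begin{lemma}\label{lem:inc}
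For $0<k<m$ and $\kappa = \min\{k,m-k\}$,
$$|g_{k+2} - g_k| \leq C (c+\log^2 m) \log^3 m \cdot \frac{\sqrt{\kappa+\log m}}{\kappa m} .$$
\end{lemma}

\begin{proof}
Let $v$ and $E$ be as in the definition of $T = T_{m,k}$. Multiplying the density of $T$ by $\frac{m}{k} t$ gives the density of $T_{m+2,k+2}$. Multiplying it by $\frac{m}{m-k}(1-t)$ gives the density of $T_{m+2,k}$. Subtracting,
\begin{align}
g_{k+2} - g_k = \frac{m^2}{k(m-k)} \E \big[ p(T) \langle v, R v \rangle \big] , \label{eq:diff}
\end{align}
where $R = P_E - \frac{k}{m} I$. Note that $\tr R = 0$.

We first remove the diagonal of $R$. For a uniformly random orthonormal basis $u_1,\ldots,u_m$ and fixed $v,R$,
$$\E \sum_i \langle u_i,v\rangle^2 \langle u_i, R u_i \rangle = m \cdot \frac{\tr R + 2 \langle v,Rv \rangle}{m(m+2)} = \frac{2}{m+2} \langle v,Rv\rangle .$$
Applying the same orthogonal map to $v$ and $E$ preserves their joint distribution and the value of $T$. Therefore,
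\begin{align}
\E \Big[ p(T) \sum_{i \neq j} v_i v_j R_{ij} \Big] = \frac{m}{m+2} \E \big[ p(T) \langle v,Rv \rangle \big] . \label{eq:off}
\end{align}

Next, we express the left hand side using XOR-fibers. For $x \in \bits^m$, let $D_x$ be the diagonal matrix with diagonal $x$. For fixed $v,E$, consider the protocol on $x,y \in \bits^m$ in which Alice uses $D_x v$ and Bob uses $D_y E$. Its XOR-fiber is
$$h_{v,E}(z) = p(\|P_E D_z v\|^2) .$$
Replacing $v$ by $D_z v$, for a uniform $z$, does not change the distribution of $(v,E)$. So the left hand side of \eqref{eq:off} equals
$$\E \sum_{i \neq j} v_i v_j R_{ij} \, \widehat{h_{v,E}}(\{i,j\}) .$$
By Theorem~\ref{thm:main} and the independence of $v$ and $E$, its absolute value is at most
\begin{align}
C (c+\log^2 m) \log^{3/2} m \cdot \E \max_i v_i^2 \cdot \E \max_{i \neq j} |R_{ij}| . \label{eq:max}
\end{align}

Finally, we bound the two maxima using \eqref{eq:beta} with $q = \lceil \log m \rceil$. Each $v_i^2$ is distributed as $T_{m,1}$, so
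$$\E \max_i v_i^2 \leq m^{1/q} \cdot \frac{1+2q}{m} \leq \frac{C \log m}{m} .$$
Let $\tau$ be the $i$'th diagonal entry of $P_E$. It is distributed as $T_{m,k}$, and $1-\tau$ is distributed as $T_{m,m-k}$. Since $P_E$ is a projection, $\sum_{j \neq i} R_{ij}^2 = \tau(1-\tau)$. Given $\tau$, the vector $(R_{ij})_{j \neq i}$ is rotation invariant. So $R_{ij}^2$ is distributed as $\tau(1-\tau)$ times an independent copy of $T_{m-1,1}$. Hence,
$$\E \max_{i \neq j} |R_{ij}| \leq m^{1/q} \sqrt{\frac{\kappa+2q}{m} \cdot \frac{1+2q}{m-1}} \leq \frac{C \sqrt{(\kappa+\log m)\log m}}{m} .$$
Combine these bounds with \eqref{eq:diff}, \eqref{eq:off} and \eqref{eq:max}, and use $\frac{m^2}{k(m-k)} \leq \frac{2m}{\kappa}$.
\end{proof}

\subsection{The Two Endpoints}

The first and last increments compare independent vectors with orthogonal vectors. For these we use a known estimate.

\begin{theorem*}[Klartag and Regev~\cite{KR}]
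There is a constant $C$ so that the following holds. Let $(v,u)$ be a uniformly random pair of orthogonal unit vectors in $\R^d$. Let $f_1,f_2$ be bounded non-negative measurable functions on the sphere, each of mean one. If
$$s = \log(2\|f_1\|_\infty) \cdot \log(2\|f_2\|_\infty) \leq d/C ,$$
then $|\E [f_1(v) f_2(u)] - 1| \leq C s/d$.
\end{theorem*}

\begin{lemma}\label{lem:end}
If $c \leq \sqrt{n}/\log n$, then $|g_1 - p(0)|$ and $|g_{m+1}-p(1)|$ are at most $\frac{1}{50}$.
\end{lemma}

\begin{proof}
Give Alice a unit vector $v \in \R^{m+2}$ and Bob a unit vector $u \in \R^{m+2}$. Bob lets $E$ be the line through $u$. The acceptance probability is $g_1$ for an independent uniform pair, and $p(0)$ for an orthogonal pair.

Fix all the coins. The protocol partitions the pairs into at most $2^c$ rectangles. Both distributions have uniform marginals. Under each of them, the rectangles with a side of measure less than $2^{-c}/100$ have total probability at most $\frac{1}{100}$.

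For each other rectangle, apply the theorem above to the normalized indicators of its sides. Its probabilities under the two distributions have ratio within $C(c+8)^2/m$ of one. This quantity is less than $\frac{1}{100}$ for large $n$, which gives the first bound. For the second, Bob lets $E = u^\perp$.
\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Theorem~\ref{thm:vsp}]
We may assume that $c \leq \sqrt n/\log n$. By Lemma~\ref{lem:end},
$$g_{m+1} - g_1 \geq \tfrac13 - \tfrac{2}{50} > \tfrac14 .$$
On the other hand, sum the bound of Lemma~\ref{lem:inc} over $k=1,3,\ldots,m-1$. Since
$$\sum_{\kappa=1}^{m/2} \frac{\sqrt{\kappa+\log m}}{\kappa} \leq C \sqrt m ,$$
we obtain
$$g_{m+1} - g_1 \leq \frac{C (c+\log^2 m) \log^3 m}{\sqrt m} .$$
As $m = \Theta(n)$, it follows that $c \geq \Omega(\sqrt n/\log^3 n)$.
\end{proof}

\appendix

\section{Strict Convexity}

\begin{proof}[Proof of Claim~\ref{clm:convex}]
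Let $\phi(t) = (1+t)^{1+\nu}$. Since $0<\nu \leq 1$, on $(-1,1]$ we have $\phi'' \geq \nu/2$ and $0 \leq \phi' \leq 4$. For $x \in \bits$, write $\phi(\alpha x) = e_\alpha + o_\alpha x$. The two bounds give
$$e_\alpha \geq 1 + \tfrac{\nu}{4} \alpha^2 \qquad \& \qquad |o_\alpha| \leq 4|\alpha| .$$
Therefore,
\begin{align*}
\E [\phi(\alpha X) \phi(\beta Y)] & = e_\alpha e_\beta + o_\alpha o_\beta \E[XY] \\
& \geq 1 + \tfrac{\nu}{4} (\alpha^2+\beta^2) - 16 \rho |\alpha \beta| \\
& \geq 1 + (\tfrac{\nu}{4} - 8\rho)(\alpha^2+\beta^2) .
\end{align*}
The claim follows because $\nu \geq 128 \rho$.
\end{proof}

\section{Stopping a Walk}

Claim~\ref{clm:stop} is a finite form of Skorokhod embedding. The proof uses the potential functions of Chacon and Walsh~\cite{CW}.

\begin{proof}[Proof of Claim~\ref{clm:stop}]
Regard $\pi = \rd(\alpha)$ and $\pi' = \sum_i p_i \rd(\alpha_i)$ as row vectors indexed by $G$. For $g \in G$, let $\psi_g(a) = |a-g|$. These functions span all functions on $G$. Each is affine between consecutive points of $G$, so
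$$\Delta(g) := \E_{\pi'} \psi_g - \E_{\pi} \psi_g = \sum_i p_i |\alpha_i - g| - |\alpha-g| \geq 0 ,$$
with equality when $g = \pm 1$.

A step from $a \neq g$ does not change the mean of $\psi_g$. A step from $g$ increases it by some $\delta_g > 0$. Set $K(g) = \Delta(g)/\delta_g$ for $g \neq \pm 1$, and $K(\pm 1) = 0$. The vectors $\pi + KP - K$ and $\pi'$ have the same inner product with every $\psi_g$, so they are equal.

Let $V = \pi' + K$. The rule is as follows. At position $g$, take another step with probability $K(g)/V(g)$, and stop otherwise. If $V(g) = 0$, stop. Let $Q$ be the substochastic matrix of one round of this rule. Then $VQ = KP$, and so
$$V = \pi + VQ .$$
The walk stops at $\pm 1$, and it cannot avoid these points forever. Hence $Q^t \to 0$ and $V = \sum_{t \geq 0} \pi Q^t$. That is, $V(g)$ is the expected number of visits to $g$. The probability of stopping at $g$ is therefore $V(g) - K(g) = \pi'(g)$.
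\end{proof}

\end{document}
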